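# POWER-LAW ROUGHNESS FORCES THE ULTIMATE SCALING EXPONENT IN A TILTED CONVECTION CELL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heat transport is studied analytically in a tilted cell whose walls are coated with randomly placed spheres, the number of spheres of radius $a$ being of order $a^{-\xi}$. The coating does not depend on the Rayleigh number, and the tilt may be arbitrarily small in a wide cell. For $1<\xi\le2$ and any Prandtl number, it is proved that every weak solution of the three-dimensional Boussinesq equations has $Nu=Ra^{1/2+o(1)}$ as $Ra\to\infty$. For $2<\xi<3$ the exponent is at least $1/\xi$. With a single sphere size matched to $Ra$, the law $Nu\asymp(Ra\,Pr)^{1/2}$ holds for $Pr\le1$ without logarithmic corrections.

---

The heat carried by a turbulent fluid between a hot and a cold plate is usually described by a power law $Nu\propto Ra^\gamma$ relating the Nusselt and Rayleigh numbers. Smooth plates give $\gamma$ between about $2/7$ and $1/3$ over many decades. Kraichnan and Spiegel predicted an ultimate regime with $\gamma=1/2$, possibly with logarithmic corrections [1,2]. Ciliberto and Laroche [3] glued spheres with a size distribution $P\propto a^{-\xi}$ on one plate. They measured $\gamma\simeq0.35$ for $\xi=2$ and $\gamma\simeq0.45$ for $\xi=1$, over one and a half decades of $Ra$. A heuristic theory for such surfaces had been proposed by Villermaux [4].

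Later experiments and simulations reached $\gamma\simeq1/2$ with periodic grooves [5,6], but in simulations the exponent falls back towards $1/3$ at larger $Ra$ [7]. Three roughness scales maintain $\gamma\simeq1/2$ for $10^8\le Ra\le10^{11}$ in two dimensions [8], and one fractal plate gives $\gamma$ up to $0.35$ [9]. The ultimate law has also been observed with radiative heating [10] and with permeable walls [11]. All these results concern finite ranges of $Ra$.

The rigorous results are mostly upper bounds. One has $Nu\le C\,Ra^{1/2}$ for flat plates [12,13] and for plates that are graphs with square-integrable slope [14]. Designed flows attain this order up to logarithms, but they are not driven by buoyancy [15]. A lower bound with exponent $7/192$ was recently proved for stochastically forced two-dimensional convection at infinite Prandtl number with free-slip walls [16]. We know of no published proof that any rough wall produces the exponent $1/2$.

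This letter gives such a proof. One fixed power-law roughness yields $\gamma=1/2$ as $Ra\to\infty$, at every Prandtl number and for every solution, steady or turbulent. No closure hypothesis is used. A lower bound for all solutions is impossible in the level, flat cell, where the fluid can stay at rest. We remove this degeneracy by tilting the cell until the high end of the hot plate lies above the low end of the cold plate.

The cell is the box $\Omega=(0,\Gamma)\times(0,1)\times(0,1)$, with $\Gamma\ge1$ and coordinates $X=(x,y,z)$. The upward unit vector is $e=(\sin\alpha,0,\cos\alpha)$, with $0<\alpha\le\pi/2$. The equations are

$$
Pr^{-1}(\partial_tu+u\cdot\nabla u)+\nabla p=\Delta u+Ra\,T e,\qquad \nabla\cdot u=0,\qquad \partial_tT+u\cdot\nabla T=\Delta T. \tag{1}
$$

We impose $T=1$ at $z=0$ and $T=0$ at $z=1$. The other walls are insulating, and every solid surface is no-slip.

The roughness covers the two plates and the two end walls. It consists of finitely or infinitely many classes of fixed spheres, arranged in successive layers. Put $d(X)=\min(x,\Gamma-x,z,1-z)$. Class $j$ occupies the layer

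$$
L_j=\{X\in\Omega:\ d_{j+1}<d(X)<d_j\},\qquad d_j=\sum_{i\ge j}w_i ,
$$

of thickness $w_j$. The total thickness $h=\sum_jw_j$ is at most $1/10$, so the core of the cell is empty.

The spheres of class $j$ have radius $a_j$. Their centres $X_m$ are those of any maximal family of disjoint open balls $B(X_m,s_j)\subset L_j$. Random deposition continued until saturation produces such a family. We require

$$
2a_j\le s_j\le w_j/4,\qquad \kappa_jw_j\ge1,\qquad\text{where }\ \kappa_j=w_ja_j/s_j^3 . \tag{2}
$$

Each point of $L_j$ is within $\sqrt3\,s_j$ of an admissible position for a centre. By maximality, the balls $B(X_m,4s_j)$ therefore cover $L_j$. The number of spheres is then $P_j\asymp w_j/s_j^3$, where $\asymp$ means equality up to constant factors. Thus $\kappa_j\asymp P_ja_j$ measures both the Stokes drag and the thermal capacitance (in the electrostatic sense) of class $j$.

Spheres centred in $z<2h$ are *hot* and have $T=1$. Those centred in $z>1-2h$ are *cold* and have $T=0$. We show below that they can be attached to their plates by wires. The remaining spheres, along the end walls, are *passive*: they have the thermal properties of the fluid and supply no heat. The tilt condition is

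$$
b:=(\Gamma-2h)\sin\alpha-\cos\alpha>0 . \tag{3}
$$

For a thin coating this is $\Gamma\tan\alpha>1$, or about $0.6^\circ$ when $\Gamma=100$.

To define the heat flow, extend $u$ by zero into the spheres and regard $T$ as a function on all of $\Omega$. Write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Let $\mathcal V$ be the space of divergence-free fields in $H^1_0(\Omega)$ that vanish on all spheres. Let $\mathcal W$ be the space of functions in $H^1(\Omega)$ that vanish on the plates and on the hot and cold spheres. Let $\zeta(z)$ equal $1$ for $z\le1/3$, equal $0$ for $z\ge2/3$, and be linear in between.

A *solution* is a Leray–Hopf weak solution. This means that, locally in time, $u\in L^\infty L^2\cap L^2\mathcal V$ and $T-\zeta\in L^2\mathcal W$, that $0\le T\le1$, and that

$$
\frac{d}{dt}\int T\varphi=\int(Tu-\nabla T)\cdot\nabla\varphi\qquad(\varphi\in\mathcal W), \tag{4}
$$

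$$
\frac1{Pr}\frac{d}{dt}\int u\cdot v=\int\Big(\frac{u\otimes u}{Pr}-\nabla u\Big):\nabla v+Ra\int T\,v\cdot e\qquad(v\in\mathcal V). \tag{5}
$$

In addition, the energy inequality holds:

$$
\frac{\|u(t)\|^2-\|u(0)\|^2}{2Pr}+\int_0^t\|\nabla u\|^2\le Ra\int_0^t\!\!\int T\,u\cdot e .
$$

Such solutions exist for all time, for finite-energy data with $0\le T\le1$. They are obtained by the usual Galerkin construction in $\mathcal V$ [17], with the temperature equation solved exactly for each approximation so that the maximum principle is kept.

Brackets $\langle\cdot\rangle$ denote any generalized limit of time averages over $(0,t)$ as $t\to\infty$. All bounds below therefore hold for both the lower and the upper limit. Let $\tau$ be any Lipschitz function with $\tau-\zeta\in\mathcal W$. The heat supplied by the hot plate and the hot spheres is

$$
\Gamma\,Nu=\Big\langle\int(\nabla T-Tu)\cdot\nabla\tau\Big\rangle , \tag{6}
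$$

and (4) shows that it does not depend on $\tau$. Conduction alone gives $Nu\le\|\nabla\zeta\|^2/\Gamma=3$, so any growth of $Nu$ is convective.

We can now state the results, which are summarized in Table I. Put $\sigma=\min(Pr,1)$. The constants $c,C,Ra_0$ never depend on $Ra$, on $Pr$, on the solution, or on the positions of the spheres.

For the power-law roughness, fix $1<\xi<3$ and $0<\varepsilon\le1$, and take

$$
a_j=2^{-j},\qquad w_j=j^{-1-\varepsilon},\qquad s_j=(w_ja_j^{\xi})^{1/3},\qquad j\ge j_0 . \tag{7}
$$

Then $P_j\asymp a_j^{-\xi}$ and $\kappa_j=a_j^{1-\xi}$. If $\Gamma\tan\alpha>1$, we fix $j_0$ so large that (2), (3) and $h\le1/10$ hold.

**Theorem 1.** *For the roughness (7), let $\beta=\max(2,\xi)$. For all $Ra\ge Ra_0$ and all $Pr>0$, every solution satisfies*

$$
Nu\ \ge\ c\,\sigma^{1-1/\beta}\,Ra^{1/\beta}\,\big[\ln(Ra/\sigma)\big]^{-(1+\varepsilon)(1+1/\beta)} . \tag{8}
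$$

*Moreover $Nu\le C\,Ra^{1/2}$ if $\xi<2$, and $Nu\le C\,Ra^{1/2}\ln Ra$ if $\xi=2$. Hence, for $1<\xi\le2$ and fixed $Pr$,*

$$
\gamma=\lim_{Ra\to\infty}\frac{\ln Nu}{\ln Ra}=\frac12 ,
$$

*uniformly over all solutions.*

**Theorem 2.** *Fix $h\le1/10$ satisfying (3). Take two layers of thickness $w=h/2$, both with radius $a=(\sigma/Ra)^{1/2}\le h/16$ and spacing $s=(wa^2)^{1/3}$. Make all spheres of the layer next to the core passive. Then every solution satisfies*

$$
Nu\asymp1+(\sigma Ra)^{1/2}.
$$

| Roughness | Radii | Number per class | Lower bound on $Nu$ | Upper bound on $Nu$ |
|---|---|---|---|---|
| fixed, $1<\xi<2$ | $2^{-j}$ | $a_j^{-\xi}$ | $Ra^{1/2}(\ln Ra)^{-3(1+\varepsilon)/2}$ | $Ra^{1/2}$ |
| fixed, $\xi=2$ | $2^{-j}$ | $a_j^{-2}$ | $Ra^{1/2}(\ln Ra)^{-3(1+\varepsilon)/2}$ | $Ra^{1/2}\ln Ra$ |
| fixed, $2<\xi<3$ | $2^{-j}$ | $a_j^{-\xi}$ | $Ra^{1/\xi}(\ln Ra)^{-(1+\varepsilon)(1+1/\xi)}$ | not estimated |
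| matched to $Ra$ | $(\sigma/Ra)^{1/2}$ | $a^{-2}$ | $1+(\sigma Ra)^{1/2}$ | $1+(\sigma Ra)^{1/2}$ |

*Table I. Roughness parameters and proved bounds, up to constant factors. The first three rows are at fixed $Pr$.*

The proofs use three known ideas. A dilute array of spheres acts as a bulk friction and a bulk heat exchanger, as in homogenization theory [18–20]. Dissipation can be bounded from below by projecting the momentum equation on a fixed field, as for body-forced turbulence [21]. Heat flux can be bounded from above with a background temperature [13,14]. Here they are combined with a field that circulates inside one layer of the roughness, and the layer is chosen according to $Ra$. No homogenization limit is taken.

We begin with the global balances.

**Lemma 1.** *Every solution satisfies*

$$
\langle\|\nabla T\|^2\rangle=\Gamma Nu,\qquad Nu\ge1,\qquad \langle\|\nabla u\|^2\rangle\le C\,Ra\,Nu . \tag{9}
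$$

*Proof.* Since $T$ is bounded, the energy inequality gives $\|u(t)\|^2+\int_0^t\|\nabla u\|^2=O(1+t)$. Also $\partial_tT$ is locally square integrable in time with values in the dual of $\mathcal W$. After mollification in time, we may therefore use functions of $T$ as test functions in (4).

Taking $\varphi=T-\tau$ shows that the time averages of $\|\nabla T\|^2$ are bounded, and gives the first identity. The plate temperatures imply $\|\nabla T\|^2\ge\Gamma$, so $Nu\ge1$.

Next take $\varphi=\psi(X)\,\eta(T)$, where $\psi$ is smooth, $\eta\in C^1[0,1]$ and $\eta(0)=\eta(1)=0$. With $H(T)=\int_0^T\eta$, this gives

$$
\Big\langle\int H(T)\,u\cdot\nabla\psi\Big\rangle=\Big\langle\int \eta(T)\nabla\psi\cdot\nabla T+\psi\,\eta'(T)|\nabla T|^2\Big\rangle . \tag{10}
$$

For a continuous function $q$, choose $\psi=1$ and $\eta'=q-\int_0^1q$. Then

$$
\Big\langle\int q(T)|\nabla T|^2\Big\rangle=\Gamma Nu\int_0^1q ,
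$$

which expresses that all isotherms carry the same mean flux (compare [22]).

Now choose $\psi=e\cdot X$, and $0\le\eta\le1$ with $\int_0^1|\eta'|=2$. Applying the last identity with $q=|\eta'|$, we bound the right side of (10) by $\Gamma Nu^{1/2}+2\max|\psi|\,\Gamma Nu\le C\,Nu$. Let $\eta\to1$ on $(0,1)$, so that $H(T)\to T$ uniformly. This gives $\langle\int T\,u\cdot e\rangle\le C\,Nu$, and the energy inequality completes the proof. ∎

The next estimate shows how one class of spheres constrains the velocity and the temperature. When the class is fixed, we omit the index $j$ from $a,s,w,P,\kappa$.

**Lemma 2.** *Let $S\subset L_j$. Let $f\in H^1(\Omega)$ vanish on every sphere of class $j$ centred within $4s$ of $S$. Then*

$$
\int_Sf^2\le C\,\frac w\kappa\,\|\nabla f\|^2,\qquad \int_S|f|\le C\,w\,\kappa^{-1/2}\,\|\nabla f\| . \tag{11}
$$

*If $f$ vanishes on one sphere and $A$ is the surrounding shell $a<r<a+\delta$, with $\delta\le a$, then*

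$$
\int_Af^2\le C\delta^2\int_A|\nabla f|^2 . \tag{12}
$$

*Proof.* The set $D_m=\Omega\cap B(X_m,4s)$ is convex and contains $B(X_m,s)$. Thus the Sobolev inequality $\|f-\bar f\|_{L^6(D_m)}\le C\|\nabla f\|_{L^2(D_m)}$ holds with a uniform constant, where $\bar f$ is the mean over $D_m$. Restricting the left side to the sphere, where $f=0$, gives $|\bar f|\,a^{1/2}\le C\|\nabla f\|_{L^2(D_m)}$. Hence

$$
\int_{D_m}f^2\le C\Big(s^2+\frac{s^3}a\Big)\int_{D_m}|\nabla f|^2\le C\frac w\kappa\int_{D_m}|\nabla f|^2 .
$$

The sets $D_m$ cover $L_j$ with bounded overlap. Summing over those that meet $S$ proves the first inequality in (11). The second follows from the Cauchy–Schwarz inequality and $|L_j|\le Cw$. Inequality (12) follows by integrating along radii. ∎

The central step is that each class separately forces a minimum heat flow, whatever happens in the other layers and in the core.

**Proposition 1.** *Assume (2) and (3). For any class with hot and cold spheres as specified above, every solution satisfies*

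$$
Nu\ \ge\ c\,\min\Big\{\kappa,\ \ \frac{Ra\,w^2}{\kappa},\ \ Pr\,\kappa w,\ \ \frac{Pr\,w}{a}\Big\}, \tag{13}
$$

*where $c$ depends only on $\Gamma$ and $b$.*

*Proof.* We first construct a circulation of unit flux inside $L_j$. Fix a smooth nondecreasing function $\theta$, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Fix a smooth $g\ge0$, supported in $(1/4,1/2)$, with $\int g=1$. Set

$$
F(x)=\theta\Big(\frac{\min(x,\Gamma-x)-d_{j+1}}w\Big),\qquad G(z)=\theta\Big(\frac{\min(z,1-z)-d_{j+1}}w\Big), \tag{14}
$$

$$
V=g(y)\,\big(FG',\ 0,\ -F'G\big).
$$

This field is smooth, divergence-free and compactly supported in $L_j$. It satisfies $|\nabla^kV|\le Cw^{-1-k}$ for $k=0,1,2$. It runs up the slope along the hot plate and returns along the cold plate.

The buoyancy acting on this circuit is

$$
\int T\,V\cdot e=\sin\alpha\int gFG'\,T-\cos\alpha\int gF'G\,T .
$$

The last integral is at most $1$, because $0\le T\le1$ and the positive part of $F'$ has integral $1$. The other integral equals

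$$
\int_0^\Gamma F\,dx-\int_{z<1/2}gFG'\,(1-T)-\int_{z>1/2}gF|G'|\,T .
$$

Since $4s\le h$, all spheres of class $j$ centred within $4s$ of $L_j\cap\{z<d_j\}$ are hot. The corresponding spheres at the top are cold. We may thus apply (11) to $1-T$ at the bottom and to $T$ at the top. As $\int F\ge\Gamma-2h$, we obtain

$$
\int T\,V\cdot e\ \ge\ b-C\kappa^{-1/2}\|\nabla T\| . \tag{15}
$$

We next make the field vanish on the spheres. For each centre of class $j$, put $Y=X-X_m$ and

$$
A_m(X)=\int_0^1t\,V(X_m+tY)\times Y\,dt .
$$

By the Poincaré lemma, $\nabla\times A_m=V$. On $B(X_m,2a)$ we have

$$
|A_m|\le Ca/w,\qquad |\nabla A_m|\le C/w,\qquad |\nabla^2A_m|\le C/w^2 .
$$

Let $\chi_m$ be a smooth cutoff at scale $a$, equal to $1$ on $B(X_m,3a/2)$ and supported in $B(X_m,2a)$. Define

$$
v=V-\sum_m\nabla\times(\chi_mA_m).
$$

This field is divergence-free and vanishes on the spheres of class $j$. It is supported in $L_j$, so it also vanishes on all other spheres. Hence $v\in\mathcal V$.

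The correction $v-V$ is supported in disjoint balls of total volume at most $CPa^3\le C\kappa a^2$. On these balls $|\nabla(v-V)|\le C/(aw)$. Three estimates follow.

First, an integration by parts gives

$$
\Big|\int T\,(v-V)\cdot e\Big|\le\sum_m\int|\chi_mA_m||\nabla T|\le C\frac aw(\kappa a^2)^{1/2}\|\nabla T\|=C\Big(\frac as\Big)^3\kappa^{-1/2}\|\nabla T\| .
$$

Thus (15) also holds with $v$ in place of $V$.

Second, using $\kappa w\ge1$,

$$
\|\nabla v\|^2\le C\Big(\frac1{w^3}+\frac{\kappa a^2}{a^2w^2}\Big)\le C\frac{\kappa}{w^2}.
$$

Third, we apply (11) to $u$ on $L_j$, and (12) with $\delta=a$ around each sphere. This bounds the inertial term:

$$
\Big|\int u\otimes u:\nabla v\Big|\le\frac C{w^2}\int_{L_j}|u|^2+\frac C{aw}\sum_m\int_{B(X_m,2a)}|u|^2\le C\Big(\frac1{\kappa w}+\frac aw\Big)\|\nabla u\|^2 .
$$

Since $\|u(t)\|/t\to0$, the time average of (5) is

$$
Ra\Big\langle\int T\,v\cdot e\Big\rangle=\Big\langle\int\nabla u:\nabla v\Big\rangle-\frac1{Pr}\Big\langle\int u\otimes u:\nabla v\Big\rangle . \tag{16}
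$$

Insert the three estimates, use (9) and the Cauchy–Schwarz inequality, and divide by $Ra$:

$$
b\ \le\ C\left[\Big(\frac{Nu}\kappa\Big)^{1/2}+\Big(\frac{\kappa\,Nu}{Ra\,w^2}\Big)^{1/2}+\frac{Nu}{Pr\,\kappa w}+\frac{a\,Nu}{Pr\,w}\right].
$$

At least one term in the bracket is at least $b/(4C)$. This is (13). ∎

The four terms have a simple meaning. Either the fluid in the layer departs from the temperature of the spheres, or its buoyancy is balanced by viscous drag, by inertia at the scale of the layer, or by inertia at the scale of a sphere. Each alternative requires a large heat flow.

We turn to the upper bound. Our walls are not graphs and may have infinite area, so the theorem of [14] does not apply.

**Proposition 2.** *Assume (2), and let $J$ be a class such that $\kappa_i\ge\kappa_J$ for all $i\ge J$. Every solution satisfies*

$$
Nu\le C\Big[\frac1{w_J}+\frac{Ra}{\kappa_J}+{\sum_{i\le J}}'\kappa_i\big(1+a_iRa^{1/2}\big)\Big], \tag{17}
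$$

*where the sum includes only classes that contain hot spheres.*

*Proof.* Take $F,G$ from (14) with $j=J$, and put $\tau_1=(1-FG)\,\zeta$. This function has the correct values on both plates, on all cold spheres, and on the hot spheres of classes $i>J$.

Its gradient is at most $C/w_J$ in $L_J$, at most $C$ in the layers $i>J$, and zero in the rest of the cell. Hence $\|\nabla\tau_1\|^2\le C/w_J$. By (11),

$$
\int|u||\nabla\tau_1|\le C\Big(\kappa_J^{-1/2}+\sum_{i>J}w_i\kappa_i^{-1/2}\Big)\|\nabla u\|\le C\kappa_J^{-1/2}\|\nabla u\| .
$$

Let $\tau_2$ equal $1$ on each hot sphere of a class $i\le J$. Let it fall linearly to $0$ across a shell of thickness $\delta_i=\min(a_i,Ra^{-1/2})$, and vanish elsewhere. These shells are disjoint. Using (12) for the second inequality,

$$
\|\nabla\tau_2\|^2\le C{\sum_{i\le J}}'\frac{P_ia_i^2}{\delta_i}\le C{\sum_{i\le J}}'\kappa_i\big(1+a_iRa^{1/2}\big),\qquad
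\int|u||\nabla\tau_2|\le C\,Ra^{-1/2}\|\nabla\tau_2\|\,\|\nabla u\| .
$$

The function $\tau=\max(\tau_1,\tau_2)$ is admissible in (6), and $|\nabla\tau|\le|\nabla\tau_1|+|\nabla\tau_2|$. With $0\le T\le1$ and (9), we find

$$
Nu\le C\,Nu^{1/2}\Big[\|\nabla\tau_1\|+(Ra/\kappa_J)^{1/2}+\|\nabla\tau_2\|\Big],
$$

which gives (17). ∎

It remains to select the class that is effective at a given $Ra$.

*Proof of Theorem 1.* Put $\mu_j=\min(\kappa_j,1/a_j)$. For $\xi\le2$ we have $\mu_j=\kappa_j$, and for $\xi\ge2$ we have $\mu_j=1/a_j$. In both cases $\kappa_j\mu_j=\mu_j^\beta$. Proposition 1 therefore gives, for every $j$,

$$
Nu\ge c\,\mu_jw_j\,\min\{\sigma,\ Ra/Q_j\},\qquad Q_j=\mu_j^\beta/w_j .
$$

The sequence $Q_j$ increases to infinity, and $Q_{j+1}/Q_j\le32$. For $Ra\ge Q_{j_0}$, choose the largest $j$ with $Q_j\le Ra/\sigma$. Then the minimum equals $\sigma$, and $\mu_j^\beta\ge Ra\,w_j/(32\sigma)$. Consequently

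$$
Nu\ge c\,\sigma^{1-1/\beta}Ra^{1/\beta}w_j^{1+1/\beta}.
$$

Since $\mu_j$ grows geometrically and $\mu_j^\beta\le Ra/\sigma$, we have $j\le C\ln(Ra/\sigma)$. With $w_j=j^{-1-\varepsilon}$, this proves (8).

For the upper bounds, let $\xi\le2$ and $Ra\ge\kappa_{j_0}^2$. Choose the smallest $J$ with $\kappa_J\ge Ra^{1/2}$. Then $\kappa_J\le2Ra^{1/2}$, $1/w_J\le\kappa_J$ and $\sum_{i\le J}\kappa_i\le C\kappa_J$. The sum $\sum_{i\le J}\kappa_ia_i=\sum_{i\le J}2^{-(2-\xi)i}$ is bounded if $\xi<2$. If $\xi=2$, it is at most $J\le C\ln Ra$. Now apply (17). ∎

*Proof of Theorem 2.* Both classes have $\kappa=1/a=(Ra/\sigma)^{1/2}$, and (2) follows from $a\le w/8$. For the layer touching the wall, each entry in (13) is at least $w^2(\sigma Ra)^{1/2}$. Together with $Nu\ge1$, this gives the lower bound. Now apply (17) with $J$ the passive layer. The sum is empty, so $Nu\le C(1/w+a\,Ra)\le C[1+(\sigma Ra)^{1/2}]$. ∎

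The lower bounds persist when the hot and cold spheres are physically joined to their plates. From each centre, run a wire parallel to the $y$ axis as far as the plane $y=7/8$, and then straight to the plate. The wires are no-slip and have the temperature of that plate. Lemmas 1 and 2 are unaffected. If the wires are thinner than their spheres, the field $v$ of class $j$ meets only wires of class $j$, and only along finitely many parallel lines.

Let $r$ be the distance to one such line. The Poincaré homotopy onto that line gives a smooth potential $A=O(r)$ with $\nabla\times A=v$. It vanishes at $X$ whenever $v$ vanishes on the perpendicular from $X$ to the line. There are smooth logarithmic cutoffs $\chi(r)$, equal to $1$ near $r=0$, whose support and whose norms $\|\chi\|+\|\nabla\chi\|+\|r\nabla^2\chi\|$ are arbitrarily small.

Subtracting $\nabla\times(\chi A)$ for each line gives a field $v'$ that vanishes near the lines and still vanishes on the spheres. It satisfies $\|\nabla(v'-v)\|\le\nu$ for any prescribed $\nu>0$. By the Sobolev inequality, the three integrals in (16) change by at most $C\nu$, $\nu\|\nabla u\|$ and $C\nu\|\nabla u\|^2$. These changes are absorbed when $\nu\le c/(\kappa w)$. So (13) and (8) hold for sufficiently thin wires, whose radii depend on the class but not on $Ra$ or $Pr$.

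The tilt may also be replaced by an overlap in height of the two coatings. Let $\alpha=0$, and choose $3h<z_2<z_1<1-3h$ with $z_1-z_2>3h$. Make the spheres along the wall $x=\Gamma$ hot when their centres lie below $z_1$. Make those along $x=0$ cold when their centres lie above $z_2$. Replace $\zeta$ by a Lipschitz function with these solid temperatures. Applying (11) to the two vertical legs of $V$ gives (15) with $b=z_1-z_2-3h$. The lower bound (8) then holds with horizontal plates.

The proof shows what the broad size distribution does in this cell. For a fixed class, the right side of (13) stops growing once $Ra$ is large, and a finer class must take over. A power law supplies a suitable class at every $Ra$. For $\xi=2$ its radius is $1/Nu$ up to logarithms, in line with the observation in [3] that the thermal layer thickness must lie within the range of sphere sizes. The logarithm in (8) appears because infinitely many classes share a coating of finite thickness. For $\xi\le2$ its power is arbitrarily close to the $-3/2$ predicted by Kraichnan, although the origin is different.

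The limits of the result should be kept in mind. Our spheres are dilute and sorted by size, they are isothermal near the plates, and they also cover the end walls. Those of [3] were mixed glass spheres on one plate of a level cell. We do not derive the measured values $0.35$ and $0.45$, and the constants are far too crude for laboratory Rayleigh numbers. We also do not treat a level cell in which all hot surfaces lie below all cold ones. For the cell considered here, a single power-law roughness with $1<\xi\le2$ imposes the ultimate exponent on every solution as $Ra\to\infty$.
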